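# The two-sided exit problem for stable processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the joint law of the infimum, supremum and endpoint of every strictly stable Lévy process with jumps of both signs. This gives the joint law of the time and place of first exit from a bounded interval. The answer is a series over the zeros of an explicit function built from the Wiener–Hopf factors, and it converges for all parameters and all times. We also locate these zeros, which give the spectrum of the killed process, to all asymptotic orders. In the non-symmetric case only finitely many eigenvalues are real, and the series converges although the eigenfunctions do not form a basis.

## 1. Introduction

Let $X$ be the strictly stable process with $\mathbf E e^{i\xi X_t}=e^{-t\psi(\xi)}$, where
$$\psi(\xi)=|\xi|^\alpha e^{-i\pi\alpha(\rho-1/2)\operatorname{sgn}\xi},\qquad \rho=\mathbf P(X_1>0).$$
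Put $\rho_+=\rho$ and $\rho_-=1-\rho$. Throughout,
$$0<\alpha<2,\qquad 0<\alpha\rho_\pm<1 .$$
Up to a change of time scale, these are all the strictly stable processes with jumps of both signs. Let $\tau$ be the exit time from $(0,1)$, and write
$$\mathbf P_x(X_t\in dy,\ \tau>t)=p_t(x,y)\,dy .$$
Let $e^{-tA}$ be the corresponding semigroup on $L^2(0,1)$. For Brownian motion, $p_t$ is the classical sine series (Lévy's triple law). We find its stable counterpart.

### Previous results

**One barrier.** The Wiener–Hopf factors are given by Darling's integral [Da]. Doney [Do] evaluated it for special parameters, Graczyk and Jakubowski [GJ] expanded it in a series for almost all $\alpha$, and Kuznetsov [Ku] expressed it through double gamma functions. The law of the supremum followed [Ku, HK]. Kuznetsov and Kwaśnicki [KK] obtained the eigenfunction expansion of the transition density on a half-line when $\alpha>1$ or $\rho=1/2$.

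**Two barriers, without time.** The exit position and the Green function are known [BGR, Ro, KW].

**Two barriers, with time.** For jumps of one sign the problem is solved by Mittag-Leffler functions [Be, Ch]. For general Lévy processes, the Laplace transform of $\tau$ is an alternating series of one-sided passage operators [Ke, KaKa]. That series does not by itself identify the spectrum.

**The symmetric spectrum.** Two-term eigenvalue asymptotics were proved in [KKMS, Kw]. The best rigorous asymptotics are due to Zhang [Zh], who found the next two corrections, as well as a representation and the nodal count of the eigenfunctions. For $\alpha=1$, Fateev, Lukyanov and Zamolodchikov [FLZ] derived a systematic expansion without a complete proof.

For non-symmetric stable processes with jumps of both signs, I know of no earlier characteristic equation, asymptotics of individual eigenvalues, or convergent eigenfunction expansion on an interval. For a related but different family of two-sided fractional operators, [DL] lists the existence of non-real eigenvalues and the finiteness of the real spectrum as open.

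### Method

We start from the classical alternating series and sum it using operators with Cauchy kernels. We then continue the sum analytically across the whole spectrum. Exactly two poles are crossed on the way, and they reduce the high spectrum to a $2\times2$ determinant. A Phragmén–Lindelöf argument gives the expansion in time.

Our determinant has the form of the one in the Geronimo–Case–Borodin–Okounkov identity [BO]. Related reductions to half-line integral equations have been used for the spectra of convolution operators with power kernels [Pa, CK].

## 2. Results

The index $j$ ranges over $\{+,-\}$. Let $\mathbf e$ be an independent exponential time of mean one, and put
$$S_+=\sup_{t\le \mathbf e}X_t,\qquad S_-=-\inf_{t\le\mathbf e}X_t .$$
The Wiener–Hopf factors $\kappa_j(z)=1/\mathbf E e^{-zS_j}$ are given by (see [GJ])
$$\log\kappa_j(z)=\frac{\sin\pi\rho_j}{\pi}\int_0^\infty\frac{\log(1+z^\alpha x^\alpha)}{x^2+2x\cos\pi\rho_j+1}\,dx. \tag{2.1}$$
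They extend analytically to the sector $|\arg z|<\pi(1/\alpha+\rho_{-j})$ of the Riemann surface of the logarithm (Lemma 5).

Let $a_j=e^{i\pi\rho_j}$ and $Z_j=(0,\infty)\cup\{a_j\}$. Give $Z_j$ Lebesgue measure plus a unit atom at $a_j$, so that
$$\int_{Z_j}f\,d\zeta=\int_0^\infty f\,d\zeta+f(a_j).$$
Define functions on $Z_j$ by
$$v_j(\zeta)=-\frac1\pi\,\frac{\zeta^\alpha\sin\pi\alpha\rho_j}{1-2\zeta^\alpha\cos\pi\alpha\rho_j+\zeta^{2\alpha}}\quad(\zeta>0),\qquad v_j(a_j)=\frac{a_j}{\alpha},$$
$$m_j(\zeta)=\kappa_{-j}(e^{-i\pi/\alpha}\zeta)\,v_j(\zeta),\qquad w_j(\zeta)=\kappa_{-j}(e^{-i\pi/\alpha}\zeta)^2\,v_j(\zeta).$$
For $\operatorname{Re}\mu>0$ set
$$D(\mu)=\sum_{k=0}^\infty\frac{(-1)^k}{k!^2}\int_{Z_+^k}\int_{Z_-^k}\left(\det\Big[\frac1{\zeta_r+\sigma_s}\Big]_{r,s\le k}\right)^{2}\prod_{r=1}^k w_+(\zeta_r)w_-(\sigma_r)e^{-\mu(\zeta_r+\sigma_r)}\,d\sigma\,d\zeta. \tag{2.2}$$
This series converges absolutely (Section 4, Step 1).

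Let $\mathcal H=L^2(Z_+)\oplus L^2(Z_-)$, with the *bilinear* pairing $\langle f,g\rangle=\sum_j\int_{Z_j}f_jg_j$. Define
$$(\mathcal Cf)_j(\zeta)=\int_{Z_{-j}}\frac{f_{-j}(\sigma)}{\zeta+\sigma}\,d\sigma,\qquad (Wf)_j(\zeta)=e^{-\mu\zeta}w_j(\zeta)f_j(\zeta),$$
$$\Phi_x=\big(m_+(\zeta)e^{-\mu(1-x)\zeta},\ m_-(\zeta)e^{-\mu x\zeta}\big)\in\mathcal H\qquad(0<x<1).$$
The operator $1+\mathcal CW$ is invertible exactly when $D(\mu)\ne0$. Finally, put
$$Y_\mu(x,y)=\big\langle\Phi_x,(1+\mathcal CW)^{-1}\mathcal C\,\Phi_{1-y}\big\rangle,$$
$$F_\mu(x,y)=\int_{Z_j}v_j(\zeta)e^{-\mu|x-y|\zeta}\,d\zeta,\qquad j=\operatorname{sgn}(y-x).$$

Below, "simple" means algebraically simple.

**Theorem 1 (characteristic equation and eigenfunctions).**

(a) The spectrum of $A$ is $\{\mu^\alpha:\operatorname{Re}\mu>0,\ D(\mu)=0\}$. If $\operatorname{Re}\mu>0$ and $D(\mu)\neq0$, then $(A-\mu^\alpha)^{-1}$ has kernel $\mu^{1-\alpha}(Y_\mu-F_\mu)$.

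(b) If $\mu^\alpha$ is a simple eigenvalue, then $\ker(1+\mathcal CW)$ is spanned by one vector $f$. The eigenfunction is $u(x)=\langle\Phi_x,f\rangle$, and the Riesz projection has kernel
$$\frac{\alpha\,u(x)\,u(1-y)}{\langle f,\zeta Wf\rangle}. \tag{2.3}$$

**Theorem 2 (the stable triple law).** For all $(\alpha,\rho)$ as above and all $t>0$,
$$p_t(x,y)=-\alpha\sum_{\mu_0:\,D(\mu_0)=0}\ \operatorname*{Res}_{\mu=\mu_0}\ e^{-t\mu^\alpha}Y_\mu(x,y). \tag{2.4}$$
The series converges absolutely and uniformly in $x,y\in(0,1)$. All but finitely many eigenvalues are simple, and a simple eigenvalue $\mu_0^\alpha$ contributes $e^{-t\mu_0^\alpha}$ times (2.3).

By scaling, if $\ell_\pm>0$ and $\ell=\ell_-+\ell_+$, then
$$\mathbf P_0\Big(\inf_{s\le t}X_s>-\ell_-,\ \sup_{s\le t}X_s<\ell_+,\ X_t\in dz\Big)=\frac1\ell\,p_{t/\ell^\alpha}\Big(\frac{\ell_-}\ell,\frac{\ell_-+z}\ell\Big)dz .$$
Put $\gamma_j=\Gamma(1+\alpha)\sin(\pi\alpha\rho_j)/\pi$. The Ikeda–Watanabe formula turns (2.4) into the exit law:
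$$\mathbf P_x(\tau\in dt,\ X_\tau\in dz)=\Big(\int_0^1p_t(x,y)\frac{\gamma_{\operatorname{sgn}(z-y)}}{|z-y|^{1+\alpha}}\,dy\Big)dt\,dz,\qquad z\notin[0,1].$$
The small deviation constant is identified as well. If $\mu_1$ is the least positive zero of $D$, then
$$\mathbf P_0\Big(\sup_{s\le1}|X_s|<\varepsilon\Big)\sim c\,e^{-(\mu_1/2\varepsilon)^\alpha}\qquad(\varepsilon\to0).$$

For orientation, put $\alpha=2$ and $\kappa_\pm(z)=1+z$ in the definitions. Only the atoms remain, $D(\mu)=1-e^{-2i\mu}$, and (2.3) becomes $2\sin(n\pi x)\sin(n\pi y)$.

We next locate the zeros of $D$. Put
$$\vartheta=\pi|\rho-\tfrac12|,\qquad\chi=\pi\alpha\rho_+\rho_-,$$
and fix $0<\eta<\min(1,\alpha)$. A *complete expansion* means an asymptotic expansion to all orders in the monomials $n^{-r-s\alpha}(\log n)^l$, with integers $r,s,l\ge0$ and finitely many $l$ for each exponent. Replacing $X$ by $-X$, we may assume $\rho\ge1/2$.

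**Theorem 3 (non-symmetric spectrum).** Let $\rho>1/2$, and put
$$\beta=\chi+(1+\alpha)\vartheta,\qquad B=\frac{\gamma_-}{\alpha}\,\big|\kappa_-(e^{-i\pi(1/\alpha-\rho)})\big|^2 .$$

(a) With finitely many exceptions, the eigenvalues are simple and non-real. They are the numbers $\lambda_n=(e^{-i\vartheta}\omega_n)^\alpha$, $n\ge n_0$, and their conjugates, where
$$\omega_n=2\pi n+\beta+i\big((1+\alpha)\log(2\pi n)-\log B\big)+O(n^{-\eta}).$$
The remainder has a complete expansion.

(b) The Riesz projections satisfy $c\sqrt n/\log n\le\|P_{\lambda_n}\|\le n^C$ for large $n$. The generalized eigenfunctions are complete in $L^2(0,1)$, but they do not form a Schauder basis.

(c) For fixed $\alpha$, as $\rho\downarrow1/2$, the number of distinct real eigenvalues is asymptotic to
$$\frac{1+\alpha}{\pi\vartheta}\log\frac1\vartheta .$$

For $k\ge1$, with $j_r=(-1)^rj$, define
$$I^j_k(\mu)=\int_{(0,\infty)^k}\frac{\prod_{r=1}^kw_{j_r}(\zeta_r)e^{-\mu\zeta_r}}{(a_j+\zeta_1)(\zeta_1+\zeta_2)\cdots(\zeta_{k-1}+\zeta_k)(\zeta_k+a_{j_{k+1}})}\,d\zeta. \tag{2.5}$$
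When $\rho=1/2$ this does not depend on $j$, and we write $I_k$.

**Theorem 4 (symmetric spectrum).** Let $\rho=1/2$, let $\mu_n^\alpha$ be the $n$-th eigenvalue, and let $\nu_n=n\pi-(2-\alpha)\pi/4$. For all large $n$,
$$e^{i(\mu_n-\nu_n)}=1+2i\sum_{k\ge1}(-1)^{nk}I_k(\mu_n),\qquad|I_k(\mu_n)|\le C^k\mu_n^{-1-k\alpha}. \tag{2.6}$$
Consequently $\mu_n-\nu_n$ has a complete expansion along even $n$ and along odd $n$. For $\alpha=1$, with $\gamma_E$ denoting Euler's constant,
$$\mu_n=\nu_n+\frac{2(-1)^n}{\pi\nu_n^2}\Big(1-\frac{4(\log\nu_n+\gamma_E-\frac12)}{\pi\nu_n}\Big)-\frac{2}{3\pi^2\nu_n^3}+O\Big(\frac{\log^2n}{n^4}\Big). \tag{2.7}$$

Theorem 4 extends the asymptotics of [Zh] to all orders. After a change of normalization, (2.7) is the formula predicted in [FLZ, (1.6)].

## 3. Preliminaries

We use the following standard facts about the killed process.

**(F1)** $A$ is the m-sectorial operator of the form $\frac1{2\pi}\int\psi\,\hat u\,\overline{\hat v}\,d\xi$ on the functions in $H^{\alpha/2}(\mathbb R)$ supported in $[0,1]$. (See [Os] for parts of non-symmetric Dirichlet forms.) It has compact resolvent and commutes with complex conjugation. Its numerical range lies in $\Sigma=\{|\arg\lambda|\le\alpha\vartheta\}$, so
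$$\|(A-\lambda)^{-1}\|\le1/\operatorname{dist}(\lambda,\Sigma).$$
Its eigenvalues satisfy $\operatorname{Re}\lambda\ge c_\alpha\cos\alpha\vartheta>0$. Our assumptions give $\vartheta<\pi/2$ and $\alpha\vartheta<\pi/2$.

**(F2)** The kernel $p_t$ is positive, bounded and continuous on $(0,1)^2$, and it satisfies the Chapman–Kolmogorov equation. By Jentzsch's theorem, the eigenvalue of least real part is unique, real and simple, with a positive eigenfunction.

We also use the Wiener–Hopf factorization [Ky, Ch. 6]: $X_{\mathbf e}$ is distributed as the difference of independent copies of $S_+$ and $S_-$. For Fredholm determinants and the analytic Fredholm theorem, see [RS].

The next two lemmas are essentially known [GJ, Ku, KK]. We prove them in the form we need.

**Lemma 5.** The function $\log\kappa_j$ is holomorphic for $|\arg z|<\pi(1/\alpha+\rho_{-j})$. This angle exceeds both $\pi$ and $\pi/\alpha$.

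Uniformly in closed subsectors, as $z\to0$, we have $\log \kappa_j(z)=O(|z|^\eta)$, and $\log\kappa_j$ has an asymptotic expansion in the terms $z^r$, $z^{s\alpha}$ and $z^r\log z$, with integers $r,s\ge1$. Moreover,
$$\kappa_j(z)=z^{\alpha\rho_j}\kappa_j(1/z), \tag{3.1}$$
$$\kappa_{-j}(z)\,\kappa_j(e^{\pm i\pi}z)=1+e^{\pm i\pi\alpha\rho_j}z^\alpha\qquad(z>0). \tag{3.2}$$

*Proof.* For $0<\operatorname{Re}s<\min(1,\alpha)$,
$$\int_0^\infty\frac{\log(1+z^\alpha)}{z^{s+1}}\,dz=\frac{\pi}{s\sin(\pi s/\alpha)},\qquad\frac{\sin\pi\rho_j}\pi\int_0^\infty\frac{x^s\,dx}{x^2+2x\cos\pi\rho_j+1}=\frac{\sin\pi\rho_js}{\sin\pi s}.$$
Mellin inversion of (2.1) therefore gives
$$\log\kappa_j(z)=\frac1{2i}\int_{\operatorname{Re}s=\eta}\frac{z^s\sin\pi\rho_js}{s\,\sin\pi s\,\sin(\pi s/\alpha)}\,ds .$$
The coefficient of $z^s$ is $O(e^{-\pi(1/\alpha+\rho_{-j})|\operatorname{Im}s|})$. This gives the continuation and the bound.

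Moving the line to the right, past poles of order at most two, gives the expansion. For irrational $\alpha$ the residues are the terms of the series in [GJ, Theorem 1].

Identity (3.1) is [GJ, Lemma 5]. Identity (3.2) is the analytic continuation of $\kappa_+(-i\xi)\kappa_-(i\xi)=1+\psi(\xi)$. ∎

Put
$$v_j^0(z)=\frac1{2\pi i}\Big(\frac1{1+e^{-i\pi\alpha\rho_j}z^\alpha}-\frac1{1+e^{i\pi\alpha\rho_j}z^\alpha}\Big),\qquad m^0_j=\kappa_{-j}v^0_j,\qquad w_j^0=\kappa_{-j}^2v_j^0 .$$
These functions are positive on $(0,\infty)$.

For $L>0$, let $T_+$ and $T_-$ be the entrance times of $[L,\infty)$ and $(-\infty,0]$. Write $\Pi_jh(x)=\mathbf E_x[e^{-T_j}h(X_{T_j})]$.

**Lemma 6.** Under $\mathbf P_0$, the density of $X_{\mathbf e}$ at $y\neq0$ is $\int_0^\infty v^0_{\operatorname{sgn}y}(z)e^{-|y|z}dz$. For $s>0$,
$$\begin{aligned}\Pi_+[e^{-s(\cdot-L)}](x)&=\kappa_+(s)\int_0^\infty\frac{m^0_+(z)e^{-(L-x)z}}{z+s}\,dz&&(x<L),\\ \Pi_-[e^{s\,\cdot}](x)&=\kappa_-(s)\int_0^\infty\frac{m^0_-(z)e^{-xz}}{z+s}\,dz&&(x>0).\end{aligned} \tag{3.3}$$

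*Proof.* By Lemma 5, $1/\kappa_j$ is bounded on $|\arg z|\le\pi$ and is $O(|z|^{-\alpha\rho_j})$ at infinity. Cauchy's formula on a keyhole contour, together with (3.2), gives
$$\frac1{\kappa_j(s)}=\int_0^\infty \frac{m_j^0(z)}{z+s}\,dz.$$
Hence $S_j$ has density $\int_0^\infty m^0_j(z)e^{-xz}dz$. Subtracting an independent copy of $S_{-j}$ multiplies the integrand by $1/\kappa_{-j}(z)$. This proves the first claim.

The strong Markov property at $T_+$ gives
$$\mathbf E_0\big[e^{-s(x+S_+-L)};\ x+S_+>L\big]=\Pi_+[e^{-s(\cdot-L)}](x)\,/\,\kappa_+(s).$$
Inserting the density of $S_+$ gives the first line of (3.3). The second line is symmetric. ∎

## 4. Proof of Theorem 1

### Step 1. A family of operators

In the sector $-\pi/\alpha\le\arg z\le0$, the function $v^0_j$ has exactly one pole:
$$z_j=e^{-i\varphi_j},\qquad\varphi_j=\pi(1/\alpha-\rho_j)\in(0,\pi/\alpha),\qquad\operatorname*{Res}_{z_j}v^0_j=-\frac{z_j}{2\pi i\alpha}.$$
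Fix $\varphi\in[0,\pi/\alpha]\setminus\{\varphi_+,\varphi_-\}$, and modify the definitions of Section 2 as follows.

- The space $Z_j$ is $(0,\infty)$, together with the atom $e^{i\varphi}z_j$ if $\varphi>\varphi_j$.
- On the half-line, $v_j(\zeta)=v^0_j(e^{-i\varphi}\zeta)$. At the atom, $v_j(\zeta)=\zeta/\alpha$.
- In $m_j$ and $w_j$ we use the factor $\kappa_{-j}(e^{-i\varphi}\zeta)$.

All other definitions are unchanged. The choice $\varphi=\pi/\alpha$ gives the objects of Section 2.

On the half-line, Lemma 5 gives
$$|v_j(\zeta)|\le C\min(\zeta^\alpha,\zeta^{-\alpha}),\qquad|m_j(\zeta)|\le C,\qquad|w_j(\zeta)|\le C\zeta^\alpha. \tag{4.1}$$
All points of $Z_\pm$ have arguments in $[0,\pi\max_j\rho_j]$, so $|\zeta+\sigma|\ge c(|\zeta|+|\sigma|)$. By Hilbert's inequality, $\mathcal C$ is bounded. By (4.1), $\mathcal CW$ is Hilbert–Schmidt.

Let $K_+$ and $K_-$ be the two off-diagonal blocks of $\mathcal CW$. Then (2.2) is the expansion
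$$D=\det(1-K_+K_-)=\sum_k(-1)^k\operatorname{tr}\big(\textstyle\bigwedge^kK_+\bigwedge^kK_-\big).$$
It converges absolutely, because $\|\bigwedge^kK\|_{HS}\le\|K\|_{HS}^k/\sqrt{k!}$. In particular, $1+\mathcal CW$ is invertible if and only if $D\ne0$.

Define $\Phi:\mathcal H\to L^2(0,1)$ by $\Phi f(x)=\langle\Phi_x,f\rangle$. The Laplace transform is bounded on $L^2(0,\infty)$. Hence $\Phi$ is bounded, and
$$\|\Phi f\|\le C(\operatorname{Re}\mu)^{-1/2}\|f\|\quad\text{if $f$ vanishes at the atoms.} \tag{4.2}$$
By Young's inequality and (4.1), $F_\mu$ is the kernel of a bounded operator $F$, whose half-line part has norm at most $C/\operatorname{Re}\mu$.

Let $\Phi^T$ be the transpose of $\Phi$, and let $Jh(y)=h(1-y)$. Then $Y_\mu$ is the kernel of
$$Y=\Phi R\,\Phi^TJ,\qquad R=(1+\mathcal CW)^{-1}\mathcal C .$$
The functions $W$, $\Phi$, $F$ and $D$ are holomorphic in $\operatorname{Re}\mu>0$.

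We shall prove that, for every $\varphi$,
$$\mu(F-Y)=q(A+q)^{-1},\qquad\text{where } L=e^{i\varphi}\mu,\quad q=L^\alpha . \tag{4.3}$$

### Step 2. The case $\varphi=0$ with $L$ large and positive

Consider the interval $(0,L)$ and killing rate $1$. Let $U$ be the free $1$-resolvent, and put
$$H_jh(x)=\mathbf E_x[e^{-T_j}h(X_{T_j});\ T_j<T_{-j}].$$
The $1$-resolvent of the killed process is $U-(H_++H_-)U$.

The strong Markov property gives $\Pi_j=H_j+H_{-j}\Pi_j$ on $(0,L)$. Hence
$$H_j=\Pi_j-\Pi_{-j}\Pi_j+H_j\Pi_{-j}\Pi_j .$$
Each crossing of the interval contributes a discount factor whose expectation is bounded by a constant less than $1$. So we may iterate, and on bounded functions
$$H_++H_-=(\Pi_++\Pi_-)-(\Pi_-\Pi_++\Pi_+\Pi_-)+(\Pi_+\Pi_-\Pi_++\Pi_-\Pi_+\Pi_-)-\cdots .$$

We compute each term applied to $U$, using Lemma 6 and Tonelli's theorem. Fix $y\in(0,1)$. On $[L,\infty)$, the kernel $U(\cdot,Ly)$ is a mixture of the functions $e^{-s(\cdot-L)}$ with weight $v^0_-(s)e^{-L(1-y)s}$.

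By (3.3), applying $\Pi_+$ turns $v_-^0$ into $m_-^0$, inserts the factor $1/(z+s)$, and produces a mixture of the functions $m^0_+(z)e^{-(L-\cdot)z}$. Applying $\Pi_-$ next turns $m_+^0(z)$ into $e^{-Lz}w^0_+(z)$ and inserts the next Cauchy factor. The same computation repeats, and it holds with the signs exchanged.

Thus the two words of length $k+1$, applied to $U$, have total kernel $\langle\Phi_x,(\mathcal CW)^k\mathcal C\Phi_{1-y}\rangle$ at the point $(Lx,Ly)$.

Since $\|W\|\le CL^{-\alpha}$, the Neumann series converges for large $L$. The killed resolvent therefore has kernel $F_L(x,y)-Y_L(x,y)$ at $(Lx,Ly)$. By scaling, this is (4.3). In particular, $D(L)\ne0$ for large $L$.

### Step 3. Rotation of contours

Fix $L$, and let $\varphi<\varphi'$ be two allowed angles, both at distance less than $\pi/2$ from $\arg L$. We claim that the quantities
$$\mu F_\mu(x,y)\ \ (x\ne y),\qquad\mu\langle\Phi_x,(\mathcal CW)^k\mathcal C\Phi_{1-y}\rangle,\qquad\operatorname{tr}(K_+K_-)^k \tag{4.4}$$
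are the same for $\varphi$ and $\varphi'$.

Substitute $z=e^{-i\varphi}\zeta$ in every variable. Each variable is then integrated against $v^0_j(z)\,dz$ on the ray $\arg z=-\varphi$, plus the mass $z_j/\alpha$ at $z_j$ if $\varphi>\varphi_j$. The remaining integrand does not depend on $\varphi$. It is a product of factors $L$, $\kappa_\pm(z)$, $e^{-\theta Lz}$ with $\theta>0$, and $1/(z+z')$.

Rotate the variables from the ray $-\varphi$ to the ray $-\varphi'$, one at a time. At every stage, the arguments of all variables, including those at atoms, lie in an interval of length at most
$$\max(\varphi'-\varphi,\ \varphi'-\varphi_+,\ \varphi'-\varphi_-)<\pi .$$
Hence $|z+z'|\ge c(|z|+|z'|)$, and no pole of a Cauchy factor is met. The multiple integrals converge absolutely by the bounds of Step 1.

In the variable being rotated, the integrand is bounded at $0$ and decays exponentially at infinity. Its only possible pole is $z_j$. Crossing it clockwise adds $-2\pi i$ times the residue, which is exactly the prescribed mass $z_j/\alpha$. This proves the claim.

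The function $\det(1-\varepsilon^2K_+K_-)$ is entire in $\varepsilon$, and $\mu\Phi(1+\varepsilon\mathcal CW)^{-1}\mathcal C\Phi^TJ$ is meromorphic in $\varepsilon$. Their Taylor series at $0$ are determined by (4.4). Taking $\varepsilon=1$, we see that $D$ and $\mu(F-Y)$, as functions of $L$, do not depend on $\varphi$.

They therefore patch together to a holomorphic and a meromorphic function on the sector $-\pi/2<\arg L<\pi/\alpha+\pi/2$. The right side of (4.3) is also meromorphic there. Step 2 and the identity theorem now give (4.3).

For $\varphi=\pi/\alpha$ we have $q=-\mu^\alpha$, and we obtain the resolvent formula in (a). From now on $\varphi=\pi/\alpha$.

### Step 4. Every zero of $D$ gives an eigenvalue

We first show that $\Phi$ is injective. Suppose $\Phi f=0$. The function
$$V(s)=\int_{Z_+}m_+f_+e^{-(\mu-s)\zeta}d\zeta+\int_{Z_-}m_-f_-e^{-s\zeta}d\zeta$$
is holomorphic in the strip $0<\operatorname{Re}s<\operatorname{Re}\mu$. It vanishes on the segment $s=\mu x$, $0<x<1$, and so it vanishes identically.

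On the line $s=\frac12\operatorname{Re}\mu+iy$, the two half-line integrals together form the Fourier transform of one function in $L^1(\mathbb R)$. The two atoms contribute $c_+e^{iya_+}+c_-e^{-iya_-}$. These exponentials have moduli $e^{\mp y\sin\pi\rho}$, so boundedness forces $c_\pm=0$. Uniqueness of the Fourier transform then gives $f=0$, because $m_j$ never vanishes.

Thus $\Phi$ is injective, and so $\Phi^T$ has dense range.

Now let $D(\mu_0)=0$. By the analytic Fredholm theorem, $(1+\mathcal CW)^{-1}=1-RW$ has a pole at $\mu_0$ with finite-rank principal part. So $R$ has a pole too. Let $R_*\neq0$ be its leading Laurent coefficient.

By what we just proved, $\Phi R_*\Phi^TJ$ has the same rank as $R_*$. Therefore *the resolvent has a pole at $\mu_0^\alpha$ of the same order as the pole of $R$, and the leading coefficients have the same rank.*

Conversely, by (F1) every eigenvalue has the form $\mu^\alpha$ with $\operatorname{Re}\mu>0$, and the resolvent is regular wherever $D(\mu)\ne0$. This proves (a).

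### Step 5. Simple eigenvalues

Suppose $\mu_0^\alpha$ is simple. By Step 4, $R$ has a simple pole with residue $R_*$ of rank one. Since $R^T=R$ and $(1+\mathcal CW(\mu_0))R_*=0$, we have $R_*=c\,f\otimes f$ with $f\in\ker(1+\mathcal CW(\mu_0))$.

Any $g$ in this kernel satisfies $g=R(\mu)(W(\mu)-W(\mu_0))g$. Letting $\mu\to\mu_0$ shows that $g$ is a multiple of $f$.

Comparing the double poles in $R'=-RW'R=R\,\zeta W R$ gives $c=-1/\langle f,\zeta Wf\rangle$. The Riesz projection is
$$-\operatorname*{Res}_{\lambda=\mu_0^\alpha}(A-\lambda)^{-1}=-\alpha\operatorname*{Res}_{\mu=\mu_0}Y,$$
and its kernel is (2.3). ∎

## 5. Reduction to a $2\times2$ determinant

Fix $\vartheta_1$ with $\vartheta<\vartheta_1<\min(\frac\pi2,\frac\pi{2\alpha})$. In this section $|\arg\mu|\le\vartheta_1$ and $|\mu|$ is large. All estimates are locally uniform in $\rho$.

Write $W=W_0+\iota E\iota^T$. Here $W_0$ is the half-line part, $\iota:\mathbb C^2\to\mathcal H$ is the inclusion of the atoms, and
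$$E=\operatorname{diag}(E_+,E_-),\qquad E_j=w_j(a_j)e^{-\mu a_j}.$$
Since $\|W_0\|\le C|\mu|^{-\alpha}$, the operator $R_0=\sum_{k\ge0}(-\mathcal CW_0)^k\mathcal C$ is well defined and uniformly bounded. Put
$$Q=\iota^TR_0\iota,\qquad d(\mu)=\det(1+QE).$$
We have $1+\mathcal CW=(1+\mathcal CW_0)(1+R_0\iota E\iota^T)$. So $D$ and $d$ have the same zeros in this region, and
$$R=R_0-R_0\iota E(1+QE)^{-1}\iota^TR_0. \tag{5.1}$$
At a simple zero of $d$, the matrix $(1+QE)^{-1}$ has a simple pole with residue of rank one. By Step 4, *a simple zero of $d$ gives a simple eigenvalue.*

In the notation (2.5),
$$Q_{jj}=-\sum_{k\text{ odd}}I^j_k,\qquad Q_{+-}=Q_{-+}=\frac1{2i\sin\pi\rho}+\sum_{k\ge2\text{ even}}I^+_k. \tag{5.2}$$
In (2.5), use $|a_\pm+\zeta|\ge\sin\pi\rho$ and (4.1), rescale by $\operatorname{Re}\mu$, and apply Hilbert's inequality. This gives
$$|I^j_k(\mu)|\le C^k|\mu|^{-1-k\alpha}. \tag{5.3}$$
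Since $w_j(\zeta)=-\pi^{-1}\sin(\pi\alpha\rho_j)\,\zeta^\alpha(1+O(\zeta^\eta))$ on the half-line, we obtain
$$Q_{jj}=\gamma_{-j}a_j^{-2}\mu^{-1-\alpha}\big(1+O(|\mu|^{-\eta})\big),\qquad\det Q=\frac{1+O(|\mu|^{-1})}{4\sin^2\pi\rho}.$$

For $|z|=1$, identity (3.1) gives $\kappa_j(z)^2=z^{\alpha\rho_j}|\kappa_j(z)|^2$. Together with $a_+a_-=-1$, this yields
$$w_j(a_j)=-\alpha^{-1}|\kappa_{-j}(z_j)|^2a_j^2e^{i\chi}.$$
Now expand $d=1+(\det Q)E_+E_-+\sum_jQ_{jj}E_j$. We find
$$d(\mu)=1+b^2e^{2i(\chi-\mu\sin\pi\rho)}\big(1+O(|\mu|^{-1})\big)-\frac{e^{i\chi}}{\mu^{1+\alpha}}\sum_jB_je^{-\mu a_j}\big(1+O(|\mu|^{-\eta})\big), \tag{5.4}$$
where
$$b=\frac{|\kappa_-(z_+)\kappa_+(z_-)|}{2\alpha\sin\pi\rho},\qquad B_j=\frac{\gamma_{-j}}\alpha|\kappa_{-j}(z_j)|^2 .$$
These constants are positive and continuous in $\rho$, and $B_+=B$.

**Lemma 7.** The entries of $Q$ have complete expansions in $\mu$.

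*Proof.* By (5.3) it suffices to treat one $I^j_k$. By Lemma 5, for arbitrarily large $N$ we can write $w_j$ as a finite sum of terms $c\,\zeta^{r+s\alpha}\log^l\zeta$, with $s\ge1$ and $r+s\alpha<N$, plus a remainder $O(\zeta^N)$. By (4.1), the remainder bound holds on the whole half-line. Expand $1/(a_\pm+\zeta)$ by Taylor's formula in the same way.

Insert these expansions in (2.5). By scaling, each product of main terms integrates to a power $\mu^{-r-s\alpha}$ times a polynomial in $\log\mu$. This holds for real $\mu$, and then for complex $\mu$ by analytic continuation. The terms containing a remainder are $O(|\mu|^{-N})$, by the argument for (5.3). ∎

We will use the following **iteration principle**. Suppose that
$$x_n=c_1n+c_2+G(x_n)+O(e^{-cn}),\qquad x_n=c_1n+O(\log n),\qquad c_1>0.$$
Suppose also that, in a sector around the positive axis, $G$ has a complete expansion and $G'(x)=O(1/|x|)$. Then $x_n-c_1n$ has a complete expansion.

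Indeed, the $k$-th iterate of $x\mapsto c_1n+c_2+G(x)$, started at $c_1n$, is within $O(n^{-k}\log n)$ of $x_n$. By Taylor's formula, each iterate differs from $c_1n$ by a sequence with a complete expansion.

## 6. The eigenvalues

### Proof of Theorem 4

Here $a_\pm=i$ and $\chi=\pi\alpha/4$. By (5.4), as $\operatorname{Re}\mu\to\infty$,
$$d=1+b^2e^{2i(\chi-\mu)}+o(1)$$
uniformly in every horizontal strip. By Rouché's theorem, $d$ has zeros whose imaginary parts tend to $-\log b$. Since $A$ is self-adjoint, it follows that $b=1$.

So the large zeros are simple, and there is exactly one within $o(1)$ of each $\nu_n=\chi+(n-\frac12)\pi$. That zero is $\mu_n$, because $\mu_n^\alpha=\nu_n^\alpha+O(1/n)$ by [Kw, Theorem 1].

Now $E_\pm=2e^{i(\chi-\mu)}$ and $Q_{++}=Q_{--}$, so
$$d=\prod_{\varepsilon=\pm1}\Big(1+2e^{i(\chi-\mu)}(Q_{++}+\varepsilon Q_{+-})\Big).$$
Near $\nu_n$, only the factor with $\varepsilon=(-1)^{n+1}$ can vanish. Its vanishing means
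$$e^{i(\mu-\nu_n)}=2i\big(Q_{+-}-(-1)^nQ_{++}\big).$$
By (5.2) and (5.3), this is (2.6). Taking logarithms and applying Lemma 7 and the iteration principle gives the complete expansions.

For $\alpha=1$ we have $\log\kappa_\pm(z)=\frac z\pi(1-\log z)+O(|z|^2)$. Hence, as $\zeta\to0$,
$$\frac{w_\pm(\zeta)}{(\zeta+i)^2}=\frac\zeta\pi\Big(1+\frac{2\zeta}\pi(\log\zeta-1)+O(\zeta^2\log^2\zeta)\Big).$$
Integration gives
$$I_1=\frac1{\pi\mu^2}-\frac{4(\log\mu+\gamma_E-\frac12)}{\pi^2\mu^3}+O\Big(\frac{\log^2\mu}{\mu^4}\Big),\qquad I_2=-\frac1{3\pi^2\mu^3}+O\Big(\frac{\log\mu}{\mu^4}\Big).$$
By (2.6), $\mu_n-\nu_n=2(-1)^nI_1+2I_2+O(n^{-4})$. This proves (2.7). ∎

### Proof of Theorem 3(a)

Here $a_\pm=ie^{\pm i\vartheta}$. The spectrum is symmetric under conjugation, so we work in the half-sector $-\vartheta_1\le\arg\mu\le0$. There $e^{-\mu a_-}$ is exponentially small and $|e^{-2i\mu\sin\pi\rho}|\le1$.

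Put $\omega=e^{i\vartheta}\mu$, so that $\mu a_+=i\omega$, and let
$$\Lambda(\omega)=\omega-\beta-i\big((1+\alpha)\log\omega-\log B\big).$$
Then
$$Q_{++}E_+=-e^{-i\Lambda(\omega)}(1+\delta(\omega)),$$
where $\delta(\omega)=O(|\omega|^{-\eta})$ is holomorphic and has a complete expansion.

For $-\vartheta/2\le\arg\mu\le0$ this term is exponentially large, so $|d|\to\infty$. In the rest of the half-sector,
$$d=1-e^{-i\Lambda(\omega)}(1+\delta(\omega))+O(e^{-c|\omega|}). \tag{6.1}$$

Since $\Lambda'=1+O(1/|\omega|)$, the map $\Lambda$ is bi-Lipschitz on a right half-plane. For large $n$, the equation $\Lambda=2\pi n$ has exactly one solution there, namely
$$\omega_n^0=2\pi n+\beta+i\big((1+\alpha)\log(2\pi n)-\log B\big)+O(n^{-1}\log n).$$
We also have the elementary bound
$$|1-e^{-i\Lambda}|\ge c\min\big(1,\operatorname{dist}(\Lambda,2\pi\mathbb Z)\big)\big(1+|e^{-i\Lambda}|\big).$$
By Rouché's theorem, $d$ has exactly one zero $\omega_n$ in the disc $|\omega-\omega_n^0|<1$. This zero is simple, and $\omega_n-\omega^0_n=O(n^{-\eta})$. The same bound shows that, for large $|\mu|$ in the half-sector,
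$$|d|\ge c\quad\text{outside the discs }|\omega-\omega_n^0|<1. \tag{6.2}$$
So there are no other large zeros. Since $\arg\lambda_n\to-\alpha\vartheta$, the eigenvalues $\lambda_n$ are non-real for large $n$.

Finally, (6.1) gives
$$\Lambda(\omega_n)=2\pi n-i\log(1+\delta(\omega_n))+O(e^{-cn}).$$
The iteration principle applies, with Cauchy's estimate supplying the bound on the derivative. ∎

### Proof of Theorem 3(c)

As $\vartheta\to0$, formula (5.4) holds uniformly. Also $b\to1$, by continuity and the proof of Theorem 4. In any fixed horizontal strip,
$$|Q_{--}E_-|\le C|\mu|^{-1-\alpha},\qquad|Q_{++}E_+|\asymp h(\operatorname{Re}\mu),\qquad h(s)=s^{-1-\alpha}e^{s\sin\vartheta}.$$
Let $s_*=(1+\alpha)\vartheta^{-1}\log(1/\vartheta)$ and fix $0<\varepsilon<1$. The function $h$ is log-convex. As $\vartheta\to0$,
$$h((1-\varepsilon)s_*)\to0,\qquad h((1+\varepsilon)s_*)\to\infty .$$
Fix a large $s_0$ and take $\vartheta$ small. We count the real zeros of $D$ in four ranges.

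*On $(0,s_0]$ there are $O(1)$.* By (F1) they stay away from $0$. The function $D$ depends continuously on $\rho$, locally uniformly in $\mu$, because $K_\pm$ do so in Hilbert–Schmidt norm. Hurwitz's theorem applies.

*On $[s_0,(1-\varepsilon)s_*]$ there are $(1-\varepsilon)s_*/\pi+o(s_*)$.* Here $h$ is small, by log-convexity. So for $|\operatorname{Im}\mu|\le1$, the function $d$ is uniformly close to $1+e^{2i(\chi-\mu\cos\vartheta)}$. It has exactly one zero in each disc of radius $\frac12$ centred at a point $(\chi+(n-\frac12)\pi)/\cos\vartheta$ of this range, and no others. Each such zero is real, because the spectrum is symmetric under conjugation.

*On $[(1+\varepsilon)s_*,\infty)$ there are none.* Here the term $Q_{++}E_+$ dominates.

*In the remaining window there are at most $C(\varepsilon s_*+1)$.* At a real zero $\mu_0$, formula (5.4) forces $h(\mu_0)\le C$. Hence, for a suitable fixed $y>0$,
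$$|d(\mu_0+iy)|\ge ce^{2y\cos\vartheta}-Ce^y\ge1 .$$
Also $d$ is uniformly bounded on the disc of radius $2y+2$ about $\mu_0+iy$. By Jensen's formula, $[\mu_0-1,\mu_0+1]$ contains a bounded number of zeros.

Letting $\varepsilon\to0$ shows that the total is asymptotic to $s_*/\pi$. ∎

## 7. Convergence of the expansion

### Bounds for the projections

Let $\rho>1/2$. In the lower half-sector, for $0\le s\le1$,
$$|e^{-s\mu a_-}|\le1,\qquad|e^{-s\mu a_+}|\le e^{(\operatorname{Im}\omega)_+}.$$
So $\Phi$, $F$ and $E$ have norms at most $Ce^{(\operatorname{Im}\omega)_+}$. Theorem 1 and (5.1) give, for large $|\mu|$,
$$\|(A-\mu^\alpha)^{-1}\|\le C|\mu|\,e^{4(\operatorname{Im}\omega)_+}\big(1+|d(\mu)|^{-1}\big). \tag{7.1}$$

On the circle $|\omega-\omega^0_n|=1$ we have $\operatorname{Im}\omega=O(\log n)$, and (6.2) holds. Integrating the resolvent over the image of this circle gives
$$\|P_{\lambda_n}\|=\|P_{\bar\lambda_n}\|\le n^C. \tag{7.2}$$

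Since $|\omega_n^0|=2\pi n+\beta+o(1)$, the arcs $|\mu|=r_n:=2\pi n+\beta+\pi$ avoid the discs in (6.2). By (7.1) and conjugation,
$$\|(A-\mu^\alpha)^{-1}\|\le Ce^{5|\mu|}\qquad(|\mu|=r_n,\ |\arg\mu|\le\vartheta_1). \tag{7.3}$$

### Proof of Theorem 2

We first show that
$$e^{-tA}=\sum_{\lambda\in\operatorname{spec}A}e^{-tA}P_\lambda, \tag{7.4}$$
with absolute convergence in operator norm. For $\rho=1/2$ this follows from the spectral theorem and Theorem 4.

Let $\rho>1/2$. When $\alpha\le1$, the bound (7.3) is too weak to close the usual contour for all $t$. We first improve it.

By (7.2) we can choose an integer $N$ with $\sum_n\|P_{\lambda_n}\||\lambda_n|^{-N}<\infty$. Put
$$G(\lambda)=\sum_{\lambda'\in\{\lambda_n,\bar\lambda_n:\,n\ge n_0\}}\Big(\frac\lambda{\lambda'}\Big)^N\frac{P_{\lambda'}}{\lambda'-\lambda}.$$
Then
$$\|G(\lambda)\|\le\frac{C|\lambda|^N}{\operatorname{dist}(\lambda,\operatorname{spec}A)}\le C|\lambda|^N\|(A-\lambda)^{-1}\| .$$
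Let $G_0$ be the sum of the principal parts of the resolvent at the finitely many remaining eigenvalues. Then
$$T(\lambda)=(A-\lambda)^{-1}-G(\lambda)-G_0(\lambda)$$
is entire. By (F1), $T$ is polynomially bounded outside the sector $|\arg\lambda|<\alpha\vartheta_1$. By (7.3), $\|T(\mu^\alpha)\|\le Ce^{6|\mu|}$ on the arcs $|\mu|=r_n$ inside it.

Choose $1<s<\pi/(2\vartheta_1)$ and $N'$ large. Apply the maximum principle to
$$T(\mu^\alpha)(1+\mu)^{-N'}e^{-\varepsilon\mu^s}$$
on the region $|\arg\mu|\le\vartheta_1$, $|\mu|\le r_n$. Let $n\to\infty$ and then $\varepsilon\to0$. This shows that $T$ is polynomially bounded inside the sector too. Hence $T$ is a polynomial.

Let $\Gamma$ be the positively oriented boundary of the sector $|\arg\lambda|\le\alpha\vartheta_1$. Since $\alpha\vartheta_1<\pi/2$,
$$e^{-tA}=-\frac1{2\pi i}\int_\Gamma e^{-t\lambda}(T+G+G_0)(\lambda)\,d\lambda .$$
The polynomial $T$ contributes zero. The contour $\Gamma$ has positive distance from the spectrum, so $G$ can be integrated term by term. This gives (7.4). The convergence is absolute by (7.2), because $\operatorname{Re}\lambda_n\ge cn^\alpha$.

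Now let $\rho$ be arbitrary. By (F2),
$$p_t(x,y)=\int_0^1p_{t/3}(x,x')\,\big(e^{-tA/3}p_{t/3}(\cdot,y)\big)(x')\,dx'.$$
Insert (7.4) at time $t/3$. Since $p_{t/3}$ is bounded, we obtain an absolutely and uniformly convergent series. Its terms are continuous kernels of the operators $e^{-tA}P_\lambda$.

By Theorem 1, for $\lambda=\mu_0^\alpha$,
$$e^{-tA}P_\lambda=-\operatorname*{Res}_{\lambda'=\lambda}e^{-t\lambda'}(A-\lambda')^{-1}=-\alpha\operatorname*{Res}_{\mu=\mu_0}e^{-t\mu^\alpha}Y .$$
The corresponding residue of $e^{-t\mu^\alpha}Y_\mu(x,y)$ is also continuous on $(0,1)^2$, so the two kernels agree everywhere. This proves (2.4). The last assertion of Theorem 2 follows from Theorems 1(b) and 3(a) and the proof of Theorem 4. ∎

### Proof of Theorem 3(b)

The upper bound is (7.2). Completeness follows from (7.4), since $e^{-tA}h\to h$ as $t\to0$.

For the lower bound, let $f$ span $\ker(1+\mathcal CW)$ at $\mu=e^{-i\vartheta}\omega_n$, and put $g=\iota^Tf$. Then $f=-R_0\iota Eg$ and $(1+QE)g=0$. The second row of the latter equation reads
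$$(1+Q_{--}E_-)g_-=-Q_{-+}E_+g_+ .$$
Since $E_-$ is exponentially small, $g_+\ne0$. Normalize $g_+=1$. Then $\|f\|\le C|E_+|$.

In $\Phi f$, the atom $a_+$ contributes a fixed non-zero multiple of $E_+e^{i\omega_nx}$. The half-lines contribute $O(n^{-1/2}\|f\|)$ in $L^2$, by (4.2). So does the atom $a_-$, because $\operatorname{Re}(\mu a_-)\ge cn$. After rescaling, the eigenfunction is therefore
$$u_n(x)=e^{i\omega_nx}+O_{L^2}(n^{-1/2}).$$
Since $\operatorname{Im}\omega_n=(1+\alpha)\log n+O(1)$, we get
$$\|u_n\|^2\asymp\frac1{\log n},\qquad\int_0^1u_n(x)u_n(1-x)\,dx=O(n^{-1/2}).$$
By (2.3), $P_{\lambda_n}$ is a multiple of $u_n\otimes Ju_n$, and it has trace one. Hence
$$\|P_{\lambda_n}\|=\frac{\|u_n\|^2}{\big|\int_0^1u_n(x)u_n(1-x)\,dx\big|}\ge\frac{c\sqrt n}{\log n}.$$
If the generalized eigenfunctions formed a Schauder basis, the $P_{\lambda_n}$ would be coordinate projections and so uniformly bounded. Hence they do not form one. ∎
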